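\documentclass{amsart}
\usepackage{amssymb,amsthm,mathrsfs}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyr}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyr}{"58}
\newcommand{\Q}{\mathbf{Q}}\newcommand{\Z}{\mathbf{Z}}\newcommand{\R}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}\newcommand{\F}{\mathbf{F}}\newcommand{\T}{\mathbf{T}}
\newcommand{\cO}{\mathcal{O}}\newcommand{\cM}{\mathcal{M}}\newcommand{\cI}{\mathcal{I}}
\newcommand{\cR}{\mathcal{R}}\newcommand{\cX}{\mathcal{X}}\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\frp}{\mathfrak{p}}\newcommand{\frm}{\mathfrak{m}}\newcommand{\frn}{\mathfrak{n}}
\newcommand{\frq}{\mathfrak{q}}\newcommand{\frd}{\mathfrak{d}}\newcommand{\frt}{\mathfrak{t}}
\newcommand{\rb}{\bar\rho}\newcommand{\cyc}{\chi_{\mathrm{cyc}}}\newcommand{\eps}{\varepsilon}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
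\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\len}{length}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\adj}{adj}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\BSD}{BSD}\DeclareMathOperator{\df}{def}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title[Strong BSD in unbounded dimension]{Strong BSD for absolutely simple modular abelian varieties over $\Q$ of unbounded dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the strong Birch--Swinnerton-Dyer Conjecture for infinitely many absolutely simple abelian varieties over $\Q$ with real multiplication, of arbitrarily large dimension. The new ingredient is the $2$-part of the conjecture in analytic rank zero, at primes with non-solvable residual image, for a class of newforms that contains all quadratic twists of newforms of odd squarefree level. Its proof compares the real points of modular curves with the tangent space of a Hecke algebra in characteristic~$2$.
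\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
Let $f\in S_2(\Gamma_0(N))$ be a newform with coefficient field $F$, and let $A/\Q$ be an abelian variety in the associated isogeny class, so that $\dim A=[F:\Q]$. Suppose that $L(f,1)\ne0$. Then $A(\Q)$ and $\Sha(A/\Q)$ are finite \cite{KL,Kato}. The strong Birch--Swinnerton-Dyer Conjecture (``strong BSD'') asserts that $\#\Sha(A/\Q)$ equals
\[ \#\Sha(A/\Q)_{\mathrm{an}}=\frac{L(A/\Q,1)}{\Omega_A}\cdot\frac{\#A(\Q)\,\#A^\vee(\Q)}{\prod_v c_v(A)}. \]
The assertion is invariant under isogeny, so we assume that $\cO_F$ acts on $A$. It then follows from statements $\BSD(f,\lambda)$, one for each prime $\lambda$ of $F$, which we recall in Section~\ref{ss:defect}. We write $\rb_\lambda$ for the Galois representation on $A[\lambda]$.

\subsection{General results}
For odd $\lambda$, the statement $\BSD(f,\lambda)$ is a consequence of the Iwasawa Main Conjecture. Kato \cite{Kato} proved one divisibility. Under various hypotheses the equality is due to Skinner--Urban \cite{SU}, Skinner \cite{Ski}, Fouquet--Wan \cite{FW}, Castella--Liu--Wan \cite{CLW} and Xu \cite{Xu}. These equalities all exclude the primes above~$2$.

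\subsection{Exact verification of strong BSD}
For elliptic curves with complex multiplication and analytic rank zero, see Burungale--Flach \cite{BF}. Burungale--Skinner--Tian--Wan \cite{BSTW} found the first infinite families without complex multiplication. The recent preprints \cite{OA1,OA2} treat all elliptic curves over $\Q$ of Selmer corank at most one.

In higher dimension, following the numerical work \cite{FLSSSW}, Keller and Stoll \cite{KS} verified strong BSD for $96$ isogeny classes of absolutely simple modular abelian surfaces. They settle the prime $2$ by an explicit descent on each surface. To go to unbounded dimension one needs a general theorem at $2$ instead. It has to cover residual images $\SL_2(\F_{2^a})$ with $a\ge2$, which do not occur for elliptic curves.

\subsection{New results in this paper}

\begin{theorem}\label{thm:A}
For every $g\ge1$ there are infinitely many absolutely simple abelian varieties over $\Q$ with real multiplication and of dimension divisible by $g$, pairwise non-isogenous over $\bar\Q$, for which strong BSD holds.
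\end{theorem}

Call a newform \emph{admissible} if it has the form $h\otimes\chi_0^{-1}$, where $\chi_0$ is a primitive Dirichlet character of odd order and conductor $P_0$, and $h$ is a weight $2$ newform of odd squarefree level $N_0P_0$ and nebentypus $\chi_0^2$. The case $P_0=1$ gives the newforms of odd squarefree level.

\begin{theorem}\label{thm:B}
Let $f$ be a quadratic twist, possibly trivial, of an admissible newform, with $L(f,1)\neq0$. If $\lambda\mid2$ and $\rb_\lambda$ has non-solvable image, then $\BSD(f,\lambda)$ holds.
\end{theorem}

There is no hypothesis on $\rb_\lambda$ at $2$ or at $\infty$. In the semistable case we obtain the following criterion, which requires no descent.

\begin{corollary}\label{cor:C}
Let $f$ have odd squarefree level $N$ and $L(f,1)\ne0$. Assume that $\rb_\lambda$ is irreducible for all $\lambda$ and non-solvable for $\lambda\mid2$, and that the $\mathscr L$-invariant of $f$ is non-zero at each $\lambda\mid p\mid N$ with $a_p(f)=1$. Then strong BSD holds for $A$.
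\end{corollary}

Theorem~\ref{thm:B} uses only published results. At odd primes, Theorem~\ref{thm:A} quotes the main theorems of the preprints \cite{FW,Xu}, and Corollary~\ref{cor:C} quotes those of \cite{CLW,Xu}.

One would like strong BSD for every newform with $\ord_{s=1}L(f,s)\le1$, and we do not prove this. Order of vanishing one, solvable images at $2$ and general levels are not treated. In Theorem~\ref{thm:A} we do not prescribe the exact dimension or a principal polarization.

\subsection{Structure of the paper}
In Section~\ref{s:zeta} we measure the failure of $\BSD(f,\lambda)$ by the ratio $u$ of Kato's zeta element to an algebraic counterpart. In Sections~\ref{s:int} and~\ref{s:family} we show that for $\lambda\mid2$ this ratio is an element of a local patched Hecke algebra. It then suffices to show that $u$ is a unit.

In characteristic $2$, the Frobenius twist of a two-dimensional representation is a subquotient of its adjoint. So the tangent space of the Hecke algebra gives a lower bound for the Selmer group. On the analytic side, Section~\ref{s:real} identifies the square of the $L$-value modulo $2$ with a value of the Poincar\'e pairing, so the same tangent space gives an upper bound for the $L$-value. In Section~\ref{s:two} we show that the two bounds agree along every divisor of a suitable component, so that $u$ has no zeros. Section~\ref{s:odd} collects the results at odd primes, and Section~\ref{s:ex} constructs the examples.

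The link between deformations and $2$-Selmer groups comes from work on modular degrees by Dummigan \cite{Dum} and Calegari--Emerton \cite{CE}. The topological argument is the analogue for curves of a lemma of Arnold \cite{Arn}. Section~\ref{s:int} is a form of Kolyvagin's argument, compare \cite{MR}; tame variables are also used in \cite{OA2} to move Selmer jumps into codimension two.

\subsection{Terms and notation}
We write $c$ for complex conjugation, $\cyc$ for the cyclotomic character, $G_v\supset I_v$ for decomposition and inertia groups, and $G_S$ for the Galois group of $\Q$ with ramification restricted to $S\cup\{\infty\}$. We fix Frobenius lifts $\varphi_v$ and lifts $\sigma_v$ of generators of tame inertia. The ring $\cO$ is a sufficiently large finite extension of $\cO_{F,\lambda}$, with uniformizer $\varpi$ and residue field $k$. The symbol $\doteq$ denotes equality up to a unit.

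\section{Zeta elements and the analytic order of $\Sha$}\label{s:zeta}

In this section $\lambda$ lies above an arbitrary prime $p$. We recall how $\BSD(f,\lambda)$ is expressed in terms of Kato's classes.

\subsection{The defect}\label{ss:defect}
Choose generators over $\cO_{F}\otimes\Z_{(p)}$, say $\partial$ of the Lie algebra of the N\'eron model and $\gamma_0$ of $H_1(A(\CC),\Z)^+$. Then $\gamma_0=\Omega\partial$ with $\Omega\in F\otimes\R$, and $(L(f^\sigma,1))_\sigma=L_f\Omega$ with $L_f\in F^\times$. Let $\Phi_v$ be the group of rational components at $v$, with $\Phi_\infty=\pi_0(A(\R))$. Taking lengths at $\lambda$, put
\[ \df(f,\lambda)=\ord_\lambda L_f-\len\Sha(A/\Q)-\sum_{v\le\infty}\len\Phi_v+\len\bigl(A(\Q)\oplus A^\vee(\Q)\bigr). \]
By $\BSD(f,\lambda)$ we mean that $\df(f,\lambda)=0$. Up to a $p$-adic unit, $\Omega_A$ is $\#\Phi_\infty$ times the norm of $\Omega$. So these statements for all $\lambda$ imply strong BSD.

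\subsection{An algebraic class}\label{ss:beta}
Let $R$ be a complete Noetherian local ring with finite residue field. Let $\rho\colon G_S\to\GL_2(R)$ be residually absolutely irreducible, with $\rho(c)$ of trace $0$ and determinant $-1$. Put $\rho_B=\rho(-1)$ and
\[ C=\mathrm{RHom}\bigl(\mathrm{R}\Gamma_c(G_S,\rho^*(1)),R\bigr)[-3]. \]
By Poitou--Tate duality, $C$ is represented by a map $d\colon C^1\to C^2$ of free modules of equal rank, compatibly with base change. We have $H^1(C\otimes W)=H^1(G_S,\rho\otimes W)$ and an exact sequence
\begin{equation}\label{eq:PT}
0\to\Sha^2(\rho)\to H^2(C)\to\rho_B/(1-c)\oplus\bigoplus_{v\in S}H^2(G_v,\rho)\to0 .
\end{equation}
The real place gives a morphism from $C$ to the complex $\cdots\xrightarrow{1+c}\rho_B\xrightarrow{1-c}\rho_B$, which ends in degree $2$. After adding an acyclic complex to $C$, it is surjective in degree $2$. Then
\[ C^2=\rho_B\oplus C',\qquad d=((1-c)E_1,E_2). \]
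If $c$ acts trivially and $2=0$, then $E_1$ induces localization at $\infty$ on $H^1$. Let $E=(E_1,E_2)$, a square matrix, and define
\[ \beta\colon\rho_B\to H^1(C),\qquad \beta(\gamma)=\adj(E)\bigl((1+c)\gamma,0\bigr). \]
If $R$ is $\Z_p$-flat and $H^2(C)$ is generically free of rank one, then $\beta$ is the image of a generator of $\det^{-1}C$. It is then well defined up to $R^\times$, and enlarging $S$ multiplies it by Euler factors.

\subsection{Kato's classes}
Let $V$ be a Hecke-stable quotient of $H^1(X_1(M),\Q_p)\otimes\Q_p[\Gal(\Q(\mu_m)/\Q)]$, and let $S$ contain the primes dividing $pMm$. We use the model of $X_1(M)$ on which the cusp $\infty$ is rational. Let $\cO[[X]]$ be the Iwasawa algebra of the cyclotomic $\Z_p$-extension. For every $p$, Kato \cite{Kato} constructs a linear map $z$ from $V$ to the Iwasawa cohomology $H^1$ of $V(1)$ with the following properties.
\begin{itemize}
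\item[(K1)] At each finite order character $\eta$, the differential $\omega=\exp^*z(\gamma)_\eta$ has cohomology class satisfying $[\omega]^+=L_S(V,\eta,1)\gamma^+$. Here $\gamma^+=\frac12(1+c)\gamma$, and $L_S$ is the operator-valued $L$-function without the Euler factors in $S$ (Theorems 5.6, 9.6, 12.5). This characterizes $z$. So $z$ is compatible with Hecke operators, degeneracy maps and twists, and enlarging $S$ multiplies it by the same factors as $\beta$.
\item[(K2)] Let $a,b>1$ be prime to $6$ and to $S$, and congruent to $1$ modulo $M$. If $\gamma$ comes from $H^1(Y_1(M),\Z_p)\otimes\Z_p[\Gal(\Q(\mu_m)/\Q)]$, then $(a^2-a[a])(b^2-b[b])z(\gamma)$ comes from the cohomology of the same lattice. Here $[a],[b]$ are the corresponding cyclotomic group elements (see (8.1.2) and Theorems 5.6, 13.6).
\item[(K3)] On the representation of a newform $f$ we have $z=u_f\beta$ with $u_f$ in the fraction field of $\cO[[X]]$. If $f$ has potentially good reduction at $p$, then $u_f\in\cO[[X]][1/p]$ (Theorems 12.4, 12.5).
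\end{itemize}
Kato's Main Conjecture says that $u_f$ is a unit of $\cO[[X]]$.

\begin{lemma}\label{lem:descent}
If $\rb_\lambda$ is absolutely irreducible and $L(f,1)\ne0$, then $\ord_\lambda u_f(0)=\df(f,\lambda)$.
\end{lemma}
\begin{proof}
Take $\rho=T_\lambda A^\vee$, so that $\rho_B=H^1(A(\CC),\Z)_\lambda$, and choose $\gamma$ with $\gamma(\gamma_0)=1$. Let $y$ generate $A(\Q_p)_\lambda$ modulo torsion, and write $\log y=l\partial$. By (K1), the Tate pairing $\langle z(\gamma),y\rangle$ equals $lL_f\prod_{v\in S}L_v(f,1)^{-1}$. The filtration of the N\'eron model gives
\[ \len A(\Q_v)[\lambda^\infty]=\len\Phi_v-\ord_\lambda L_v(f,1), \]
with an additional term $\ord_\lambda l$ when $v=p$.

On the other hand, the colength of $\beta(\gamma)$ in $H^1(G_S,\rho)$ is the length of the torsion of $H^2(C)$. Combine this with \eqref{eq:PT}, local duality and the exact sequence
\[ 0\to H^1(G_S,\rho)\to H^1(G_p,\rho)/H^1_f\to\Sha(A/\Q)[\lambda^\infty]^\vee\to\Sha^2(\rho)\to0 . \]
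We find that $\langle\beta(\gamma),y\rangle$ has valuation $\len\Sha(A/\Q)+\len\Phi_\infty+\sum_{v\in S}\len A(\Q_v)[\lambda^\infty]$. Subtracting gives the claim.
\end{proof}

\section{Integrality over the Hecke algebra}\label{s:int}

Until the end of Section~\ref{s:two} we have $p=2$, and $f=f_0\otimes\psi_0$ is as in Theorem~\ref{thm:B}, with $f_0=h\otimes\chi_0^{-1}$ admissible. By Dickson's classification, $\rb=\rb_\lambda$ has image $\SL_2(\F_{2^a})$ with $a\ge2$. This group is simple, so $\Q(\rb)$ is linearly disjoint from every solvable extension of $\Q$. The aim of this section is to show that the ratios $u$ for forms congruent to $f$ fit together integrally.

\subsection{Hecke modules}\label{ss:hecke}
Let $N_1$ be an odd squarefree multiple of $N_0$, prime to $P_0$, such that $\rb(\varphi_q)$ has order $2$ for $q\mid N_1/N_0$. We require that $N_1$ have at least three prime factors, one of them congruent to $-1$ modulo $12$. This excludes elliptic points. \emph{The letter $q$ denotes a prime factor of $N_1$.} Let $\Sigma$ be the set of places dividing $2N_1P_0\infty$.

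Let $Q$ be a product of distinct primes $\ell\notin\Sigma$ with $2^{n+1}\mid\ell-1$ such that $\rb(\varphi_\ell)$ has distinct eigenvalues, and choose one eigenvalue for each $\ell$. Put
\[ P=P_0Q,\qquad M=N_1P,\qquad \Lambda_n=\cO[(\Z/Q)^\times\otimes\Z/2^n],\qquad \chi=\chi_0[\,\cdot\,]\colon(\Z/P)^\times\to\Lambda_n^\times . \]
We consider the cohomology of $X_0(M)$ with nebentypus $\chi^2$. A rational matrix $g$ that reduces to an invertible $\mat ab0d$ modulo $P$ acts by $\chi(a/d)g^*$. We use this normalization for the Hecke operators prime to $P$ and for the Atkin--Lehner involutions $w_q$.

Let $\frm$ be the maximal ideal of the full Hecke algebra, including $T_2$, that is given by $h$, by $U_q\equiv1$ and by the chosen eigenvalues. Let $H_n$ and $\T_n$ be the localizations at $\frm$ of the cohomology and of the Hecke algebra. They arise from the corresponding objects $H_n^\circ$, $\T_n^\circ$ for the nebentypus $\chi_0^2[\,\cdot\,]$ by base change along the squaring map of the group. As in \cite{TW}, $H_n$ and the module of cusp forms are free over $\Lambda_n$ of rank independent of $Q$, because the covering is \'etale and $\frm$ is not Eisenstein. So is $\T_n$, which is dual to the cusp forms.

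We have $H_n=\rho_B\otimes_{\T_n}\cM_n$, where $\rho\colon G_\Q\to\GL_2(\T_n)$ has determinant $\cyc$ and Frobenius traces $T_\ell$. Let $v=q$, or let $v=2$ and $T_2\notin\frm$ (the \emph{ordinary} case). Let $\alpha_v$ be the unramified character given by $U_q$, respectively by the unit root. Then $\Tr\rho=\alpha_v+\cyc\alpha_v^{-1}$ on $G_v$. For $g,g'\in G_v$ we have
\begin{equation}\label{eq:local}
\bigl(\rho(g)-\cyc\alpha_v^{-1}(g)\bigr)\bigl(\rho(g')-\alpha_v(g')\bigr)=0,\qquad(\rho(\sigma_q)-1)(U_q^2-1)=0,
\end{equation}
as one checks on old and new forms separately.

\subsection{Limits}
We patch along a fixed non-principal ultrafilter, as in \cite{Sch}. The limit of modules, complexes or maps of bounded size is formed modulo each open ideal, and then one takes the inverse limit.

For sets $S_n$ of bounded cardinality, consider the Galois groups over $\Q$ of the maximal pro-$2$ extensions of $\Q(\rb)$ unramified outside $S_n$. They are quotients of a single finitely generated profinite group, so they have a limit $\Gamma$. It receives maps from the local Galois groups, and for finite coefficients $H^1(\Gamma,-)$ is the limit of the groups $H^1(G_{S_n},-)$. For a general module over a complete local ring, cohomology means the direct limit of the continuous cohomology of its finitely generated submodules. With this convention the limit of the complexes $C$ computes $H^1(\Gamma,\rho\otimes W)$ for all modules $W$.

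\subsection{The integrality statement}
Put $R=\T_n[\Z/2]$ and $\tilde H=H_n[\Z/2]$, and twist $\rho$ by $\psi_0\colon G_\Q\to\Z/2$. By (K3) we have $z=\tilde u_n\beta$ on $\tilde H$, with $\tilde u_n\in R[[X]][1/2]$.

\begin{proposition}\label{prop:int}
The operator $\tilde u_n(1+c)$ preserves $\tilde H[[X]]$.
\end{proposition}
\begin{proof}
We may enlarge $\cO$, and we take $E$ to be defined over the reduced subring of $R$ generated by traces. For each point $x\colon R\to\cO$, let $\gamma_x$ generate the $c$-invariants of $\rho_B\otimes_x\cO$. Let $E_x$ be the specialization of $E$ at $x$, followed by the projection modulo $\gamma_x$. The vector of signed maximal minors of $E_x$ is $\adj(E)(\gamma_x,0)$. We will add variables so that these minors become coprime and $\det E$ becomes non-zero modulo $\frm$.

\emph{Step 1: auxiliary primes.} Let $K_0=k((X))$, and let $V$ be the cyclotomic deformation of $\rb$ over $K_0$. Then $H^0(G_v,V)=H^2(G_v,V)=0$ for all finite $v$. Consider over $K_0$ the matrices $E_x$, and also $E$ if $\rb(c)=1$. Each has a kernel $\cH\subset H^1(G_S,V)$ and a cokernel dual to some $\cH'\subset H^1(G_S,V^*(1))$. The difference $\dim\cH-\dim\cH'$ is $1$ for $E_x$ and $0$ for $E$.

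Let $\tau\in G_{\Q(\mu_{2^\infty})}$ be such that $\rb(\tau)$ has order $2$. Evaluation at $\tau$ modulo $\tau-1$ is a linear form on both $H^1(G_S,V)$ and $H^1(G_S,V^*(1))$. The image of Galois contains the scalar $1+X$. So a non-zero class restricts, on the subgroup acting trivially on $\rb$ and $\mu_{2^\infty}$, to a homomorphism whose image spans the representation and is stable under $1+X$. The class is therefore killed only by a set of $\tau$ of measure zero. Hence we can choose $\tau_1,\dots,\tau_s$, with $s$ larger than all dimensions involved, whose linear forms are in general position on every $\cH$, on every $\cH'$ and on $H^1(G_S,V^*(1))$.

For each $j$ choose primes $m_1,\dots,m_s\equiv1\bmod2^{j+1}$ with $\rb(\varphi_{m_i})$ of odd order $>1$. Then choose primes $\ell_i\equiv1\bmod2^{j+1}$ whose Frobenius elements tend to $\tau_i$ as $j\to\infty$, such that $\ell_i$ is a non-residue modulo $m_{i'}$ exactly when $i=i'$. Twist by the universal characters of order $2^j$ modulo the $\ell_i$ and the $m_i$, and pass to the limit. We obtain $C$, $E$ and $z$ over $R\otimes\cI$, where
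\[ \cI=\cO[[X,Y_1,\dots,Y_s,Z_1,\dots,Z_s]] \]
and $Y_i$, $Z_i$ belong to $\ell_i$, $m_i$. Put $\frq=(\varpi,Y,Z)$. By (K2), $z$ is integral over $\cI_\frq$.

\emph{Step 2: the minors.} We work over $K_0[[Y,Z]]$. The local complex at $m_i$ is acyclic. The one at $\ell_i$ is the Koszul complex on $(Y_i,Z_i'^2)$, where $Z_i'\equiv Z_i$ modulo $(Y)+(Z)^2$. The $\tau_i$ detect all of $H^1(G_S,V^*(1))$. So by Poitou--Tate duality each of our matrices has cokernel $\bigoplus_iH^2(G_{\ell_i},V)=K_0^s$ at $Y=Z=0$. After splitting off an identity block, it therefore has $s$ rows. Giving $Y$ weight $2$ and $Z$ weight $1$, their initial forms are
\[ Y_ia_i+Z_i^2b_i\qquad(1\le i\le s), \]
where $a_i$ and $b_i$ are the finite and the singular part at $\ell_i$ on the kernel at $Y=Z=0$.

Let $J$ be a set of $\dim\cH'$ indices. Suppose that a class is killed by the $a_i$ with $i\in J$ and by the $b_i$ with $i\notin J$. By global reciprocity and general position on $\cH'$, it is killed by all $b_i$, so it lies in $\cH$. In the case of $E$ it must be zero, and hence $\det E\ne0$. In the case of $E_x$ these classes form a line, on which no $a_i$ with $i\notin J$ vanishes.

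For $E_x$, the vector $v$ of maximal minors of the initial matrix is thus non-zero, and it is linear in each pair $(Y_i,Z_i^2)$. Suppose that its entries had a common factor in $K_0[Y,Z^2]$, involving the $i$th pair. Dividing by it would give a kernel vector independent of that pair, which forces $a_i(v)=0$. Taking $J\not\ni i$ contradicts this. So the maximal minors of $E_x$ are coprime in $K_0[[Y,Z]]$, and hence in the factorial ring $\cI_\frq$.

If $\rb(c)\ne1$, we may add to $E_1$ any map into the direct summand $(1+c)\rho_B$ without changing $d$. Since the minors are non-zero, we can arrange $\det E\ne0$ in this case too.

\emph{Step 3: conclusion.} Let $\gamma\in\tilde H$. As $dz(\gamma)=0$, we have $z(\gamma)=\adj(E)(U,0)$ with
\[ U=E_1z(\gamma)/\det E\in\tilde H^+\otimes\cI_{(\varpi)}. \]
After inverting $2$, the $x$-component of $z(\gamma)$ is the vector of minors of $E_x$ tensored with the coordinate vector of $U$ along $\gamma_x$. By coprimality, $U\in\tilde H\otimes\cI_\frq[1/2]$. Hence $U\in\tilde H\otimes\cI_\frq$. Now set $Y=0$, and then $Z=0$. At each stage $z$ and $\beta$ acquire the same Euler factors, which are not zero divisors. So $U$ specializes to a unit multiple of $\tilde u_n(1+c)\gamma$. This element is therefore integral at $(\varpi)$, and it is integral at the other height one primes by (K3).
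\end{proof}

\section{A family of representations in characteristic $2$}\label{s:family}

We now choose $Q$ and $N_1$ so that the patched Hecke algebra has a component with generic local behavior and minimal Selmer group.

\subsection{A canonical class}
Let $V$ be a representation of rank $2$ with trivial determinant over an $\F_2$-algebra $R$, and let $\mathrm{Fr}\colon V\to V'$ be the map to its Frobenius twist. The scalars lie in $\ad^0V$, and $\ad^0V/R=V'$. The extension
\[ 0\to V'\to\ad V/R\xrightarrow{\Tr}R\to0 \]
defines a class $\vartheta\in H^1(V')$. It is the class of the torsor of quadratic forms on $V$ with polar form $\det$; compare Poonen--Rains \cite{PR}, where the formula in (2) below appears for $R=\F_2$. A \emph{twist} is a class in $H^1(\ad V\otimes W)$ given by a homomorphism to the scalars $W$.

\begin{lemma}\label{lem:theta}
\begin{enumerate}
\item If $y\in H^1(V'\otimes W)$ is the image of $\tilde y\in H^1(\ad^0V\otimes W)$, then $y\cup\vartheta=0$. If moreover $y\in W\vartheta$, then $\tilde y$ becomes a twist in $H^1(\ad V\otimes W)$. Also $\vartheta\cup\vartheta=0$.
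\item For $x\in H^1(V)$ we have $x\cup x=\vartheta\cup\mathrm{Fr}(x)$.
\item If $V^+\subset V$ is a stable direct summand of rank one, then $\vartheta$ comes from $H^1(V'^+)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The module $\ad^0V$ is dual to $\ad V/R$, so its connecting map is the cup product with $\vartheta$. The coboundary of a matrix of trace $1$ lifts $\vartheta$ to $\ad^0V$ and is trivial in $\ad V$. (2) Apply a quadratic form with polar form $\det$ to the relation $x_{gh}=x_g+gx_h$. (3) Take the matrix of trace $1$ to be triangular.
\end{proof}

For the group $\SL_2(\F_{2^a})$ with $a\ge2$, we have $H^1(V')=k\vartheta\ne0$ and $H^1(\ad V)=0$. Moreover, every non-zero submodule of $\ad V$ contains the scalars. See \cite{CPS} and \cite[Lemma~42]{Dic}.

\subsection{Local deformation rings}
For $v\in\Sigma$, let $R_v$ be the ring of \cite[\S3]{KW2} that parametrizes framed lifts of $\rb|_{G_v}$ with determinant $\cyc$ of the following kind:
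\begin{itemize}
\item odd, if $v=\infty$;
\item flat, with the residual value of $T_2$ prescribed by $\frm$, if $v=2$;
\item extensions of $1$ by $\cyc$, if $v=q$;
\item of the inertial type of $f_0$, if $v\mid P_0$.
\end{itemize}
These rings are flat over $\cO$ of relative dimensions $2,4,3,3$, and their completed tensor product is a domain. We write $a_2$ for the trace of the crystalline Frobenius, which maps to $T_2$.

In the non-ordinary case, Fontaine--Laffaille theory gives $R_2=\cO[[a_2,x_1,x_2,x_3]]$. In the ordinary case, a lift in characteristic $2$ with its invariant line has the form $\mat{\alpha^{-1}}{\xi}{0}{\alpha}$, where $\alpha$ is unramified and $\alpha(\varphi_2)=a_2$. The cocycle $\alpha^{-1}\xi$ is \emph{flat}: it factors through the extension of $\Q_2^{\mathrm{nr}}$ generated by the square roots of units. The flat cocycles of an unramified character form a free module of rank two, compatibly with base change \cite[\S3.2.5]{KW2}.

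\begin{lemma}\label{lem:at2}
\begin{enumerate}
\item In the non-ordinary case, a twist with values in an $R_2/\varpi$-module is tangent to $R_2$ only if it is unramified.
\item Let $V$ be a ramified point of $R_2/\varpi$ over a field, with $a_2\ne0,1$. Then $\vartheta\ne0$ in $H^1(G_2,V')$, and $\vartheta^\perp$ is the line spanned by $\vartheta$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The ring $R_2$ is smooth, and unramified twists are tangent to it. By Nakayama's lemma it suffices to treat the closed point. Over the unramified quadratic extension of $\Q_2$, the representation $\rb\otimes(1+\eps\psi)$ is a sum of two characters. If it is flat, inertia acts on them through the fundamental characters, so $\psi$ is unramified.

(2) We have $H^0=H^2=0$, so $\dim H^1=2$. It suffices to show that $\vartheta\ne0$. In the ordinary case the image is a non-abelian triangular group, which lies in no orthogonal group. In the non-ordinary case, $\vartheta=0$ would give a matrix of trace $1$ whose coboundary is a non-zero homomorphism $\psi$ to the scalars. By (1), $\psi$ is unramified. The twist by $\psi$ then changes $a_2$, so it is not a coboundary.
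\end{proof}

If $\rho|_{G_q}$ is unipotent and triangular, we write $s_q$ and $t_q$ for the upper right entries of $\rho(\varphi_q)$ and $\rho(\sigma_q)$.

\subsection{Patching}
We use Taylor--Wiles primes $\ell$ that split in $\Q(\mu_{2^{n+2}},v^{1/2^n}:v\in\Sigma\setminus\{\infty\})$. Then $[\,\cdot\,]$ is trivial on $G_v$ for $v\in\Sigma$. Consider the deformations of $\rb$ that are framed at $\Sigma$ and unramified outside $\Sigma$ and $Q$, have determinant $\cyc$ on each $G_v$ with $v\in\Sigma$, and have an unramified character lifting the chosen eigenvalue at each $\ell\mid Q$. The representation over $\T_n^\circ$, twisted by $\chi_0^{-1}$, is of this kind.

Let $r$ be the number of prime factors of $Q$. By the Greenberg--Wiles formula, the tangent space relative to the local framed rings at $\Sigma$ has dimension $r-1+\dim H^1_\perp$. Here $H^1_\perp\subset H^1(G_\Sigma,\ad\rb)$ is defined by the vanishing of one diagonal entry at each $\varphi_\ell$.

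By the facts after Lemma~\ref{lem:theta}, a class that is not a twist restricts non-trivially to the compositum of $\Q(\rb)$ with the above Kummer field, and the span of its values there contains the scalars. So it is removed from $H^1_\perp$ by a suitable $\ell$. The twists form a space of dimension $\#\Sigma$. Hence for some fixed $r\ge1$ and every $n$ we find $Q=Q_n$ for which the relative tangent space has dimension $r+\#\Sigma-1$; compare \cite[\S5]{KW2}.

Let $\Lambda,\T,\T^\circ,H,\cM,\Gamma,\rho$ be the limits. Then $\Lambda$ is a power series ring over $\cO$ in $r$ variables, and $\T$ is local. The modules $\T$, $\T^\circ$ and $H=\rho_B\otimes\cM$ are finite and free over $\Lambda$.

\begin{lemma}\label{lem:codim}
\begin{enumerate}
\item Each of the following conditions has codimension at least $1$ in $\operatorname{Spec}\T/\varpi$: $a_2$ takes a given value; $\rho$ is unramified at $2$; all $\rho|_{G_q}$ are unipotent and the ratios $(s_q:t_q)$ satisfy a given non-trivial equation. Two independent conditions of this kind have codimension at least $2$. So do the conditions $\rho(c)=1$ and $\rho|_{G_q}=1$.
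\item Any family of $k[[t]]$-points of the rings $R_v$, $v\in\Sigma$, comes up to conjugation from a point of $\T$ with values in a finite extension of $k[[t]]$.
\end{enumerate}
\end{lemma}
\begin{proof}
The ring $\T$ is finite and flat over $\T^\circ$, with the same local representations at $\Sigma$. So we may work with $\T^\circ$. After adding $4\#\Sigma-1$ framing variables, it is finite over a power series ring in $r+\#\Sigma-1$ variables over the local framed rings. Its special fiber then has pure dimension $(r+\#\Sigma-1)+3\#\Sigma$.

The local representations that occur in characteristic $2$ lie in loci of dimension $4$ at $2$, of dimension $2$ at $\infty$, and of dimension $3$ elsewhere. At $q$ the locus is that of commuting pairs in $\SL_2$ whose second member is unipotent. These dimensions add up to $3\#\Sigma$. So it suffices to check (1) on the local loci, which is a count of parameters. For example, an ordinary flat representation with $a_2=1$ is a homomorphism from $\Gal(\Q_2(\sqrt{-1},\sqrt5)/\Q_2)$ to a unipotent subgroup. It depends on three parameters, and on two if it is unramified.

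For (2), by \cite[Theorem~10.1, Corollary~4.7]{KW2} there is a lift of $\rb$ unramified outside $\Sigma$ that gives a point of every $R_v$. It is modular by \cite[Theorem~4.1]{KW1}, hence ramified at every $q$. A component of the framed $\T^\circ$ through this point is finite over the power series ring over $\widehat\bigotimes_v R_v$. The latter is a domain of the same dimension, so the map on spectra is surjective.
\end{proof}

\begin{lemma}\label{lem:mult1}
If $\rho|_{G_2}$ is not scalar modulo a prime $\frp$ of $\T$, then $\cM_\frp\cong\T_\frp$.
\end{lemma}
\begin{proof}
In the non-ordinary case $\cM_n\cong\T_n$ by \cite[Proposition~2.4]{Buz}. In the ordinary case, the Tate module of the multiplicative part of the $2$-divisible group is free of rank one over $\T_n$, because its Lie algebra is dual to the cusp forms. It contains the image of $g-\alpha_2(g)$ for all $g\in G_2$, and both facts pass to the limit. For some $g$, the matrix $\rho(g)-\alpha_2(g)$ has an entry that is a unit at $\frp$. So the identity of $\cM_\frp$ factors through $\T_\frp$. Finally, $\cM_\frp\neq0$, since $H$ contains a copy of $\T$.
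\end{proof}

\begin{proposition}\label{prop:u}
There is $u\in\T$ such that $z=u\beta$ on $H$ at $X=0$. If $u$ is a unit, then $\BSD(f,\lambda)$ holds.
\end{proposition}
\begin{proof}
By Proposition~\ref{prop:int}, the operators $\tilde u_n(0)(1+c)$ have a limit $U$ on $H[\Z/2]$. It commutes with $\T[\Z/2]$ and satisfies $U=cU=Uc$. At a prime of height one, Lemmas~\ref{lem:codim} and~\ref{lem:mult1} show that $H$ is free of rank one over the group ring $\T[\langle c\rangle]$. So there $U=\tilde u(1+c)$ for a unique scalar $\tilde u$. As $\T$ is free over $\Lambda$, it follows that $\tilde u\in\T[\Z/2]$.

Up to a unit, $u$ is the image of $\tilde u$ under the augmentation. The ring $\T[\Z/2]$ is local, so $\tilde u$ is a unit if $u$ is. At the point given by $f_0$ and the sign character, $\tilde u$ has the same valuation as $u_f(0)$. Now apply Lemma~\ref{lem:descent}.
\end{proof}

\subsection{Making the Selmer group small}
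The following choice of primes is of the kind used by Le Hung and Li \cite{LHL}.

\begin{proposition}\label{prop:comp}
For a suitable $N_1$ there is an irreducible component $\cX$ of $\operatorname{Spec}\T/\varpi$ whose generic representation $V$ has the following properties.
\begin{enumerate}
\item It is ramified at $2$ and at every $q$, and $a_2\ne0,1$. In particular, $V$ has a unique $G_q$-stable line $V_q^+$.
\item A class in $H^1(\Gamma,V')$ that is orthogonal to $\vartheta$ at $2$ and comes from $V_q'^+$ at every $q$ is a multiple of $\vartheta$.
\end{enumerate}
\end{proposition}
\begin{proof}
Start with any allowed $N_1$. Enlarging $k$, choose $k[[t]]$-points $V_v$ of the $R_v$ that satisfy (1) over $k((t))$. Take the classes in $H^1(G_v,V_v')$ that satisfy the condition in (2) over $k((t))$, with no condition at $\infty$ and at $P_0$. Let $L_v\subset H^1(G_v,\rb')$ be their image.

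Each $L_v$ is isotropic. This follows from Lemma~\ref{lem:at2} at $2$ and from the isotropy of a line at $q$. At the other places $H^1(G_v,V'_v)$ is torsion.

Suppose that the Selmer group defined by the $L_v$ contains some $y\notin k\vartheta$. Then $y$ is non-zero on the kernel of $\rb$. So there is a new prime $q$ with $\rb(\varphi_q)$ of order $2$ and $y|_{G_q}\ne0$. Add $q$ to $N_1$ and choose $V_q$. In the plane $H^1(G_q,\rb')$, the subspace $L_q$ is a ramified line, while $y$ spans the unramified line, which is its own annihilator. By reciprocity against $y$, every class in the new Selmer group vanishes at $q$. So the new Selmer group is a proper subgroup of the old one. After finitely many steps it is contained in $k\vartheta$.

Lift the $V_v$ to a point of $\T$ over a discrete valuation ring, using Lemma~\ref{lem:codim}. The integral classes that satisfy the conditions of (2) form a saturated sublattice of $H^1(\Gamma,V')$. The Taylor--Wiles primes contribute no cohomology for $\rb'$, so the reduction of this lattice injects into $k\vartheta$. Thus the lattice has rank at most one. Where all $t_q\neq0$, the conditions of (2) are linear equations with regular coefficients. By semicontinuity, any component $\cX$ through this point has the required properties.
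\end{proof}

\section{Real points of modular curves}\label{s:real}

In this section we give two descriptions of the $L$-value
\[ e\colon H_n\to\Lambda_n,\qquad e(x)=\sum_{a\in(\Z/P)^\times}\chi(a)\int_{a/P}^\infty x . \]
The integrals make sense because $\frm$ is not Eisenstein. Note that $e(cx)=e(x)$.

\subsection{The square of the $L$-value}
Let $\frt\subset\T_n$ be the product over $q$ of the ideals generated by the entries of $\rho(\sigma_q)-1$. Elements of $\frt H_n$ are new at every $q$, so $w_q=-U_q$ on them.

\begin{proposition}\label{prop:wu}
There is a perfect symmetric pairing $B\colon H_n\times H_n\to\Lambda_n$ for which $\T_n$ is self-adjoint and $B(cx,cy)=-B(x,y)$, such that the following congruences hold modulo $\varpi$ for $x\in\frt H_n$.
\begin{enumerate}
\item For each prime $q_0\mid N_1$,
\[ B(x,x)\equiv\chi(2)^2\,e\Bigl((1+T_2)\prod_{q\ne q_0}(1+U_q)\,x\Bigr)^2 . \]
\item If the prime $j\nmid2M$ is a non-residue modulo some $q$, then $B(x,T_jx)\equiv0$.
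\end{enumerate}
\end{proposition}
\begin{proof}
For $j=1$ or a prime $j\nmid2M$, let $\cD_j$ be the set of matrices $g=\mat{a}{b/P}{Mb'}{d}$ of determinant $-j$, with $a,b,b',d\in\Z$ and $b$ prime to $P$. It is a double coset of $\Gamma_0(M)$, stable under $g\mapsto\adj g$. Put $\nu(g)=\chi(b^2/j)$ and $[\cD_j]=\sum_{g\in\Gamma_0(M)\backslash\cD_j}\nu(g)g^*$. Comparing coset representatives gives $[\cD_j]=[\cD_1]T_j$ and $[\cD_1]\doteq c\,w_PU_P$. Define
\[ B(x,y)=\int_{X_0(M)}x\cup[\cD_1]\prod_q(-w_qU_q)\,y . \]
The operator $U_M$ is a unit, so the stated properties of $B$ are the usual ones of the Poincar\'e pairing twisted by $w_M$ and $c$. For $x\in\frt H_n$ we have $B(x,T_jx)=\int x\cup[\cD_j]x$.

Let $Y$ be the curve that defines the correspondence $\cD_j$. It has an orientation-reversing involution $\iota$ that exchanges the two projections, and the last integral is $\int_Y\nu\cdot x\cup\iota^*x$. Represent the Poincar\'e dual of $x$ by a $1$-cycle $\xi$ with local coefficients that avoids the cusps and is transverse to $\iota\xi$. The points of $\xi\cap\iota\xi$ that are not fixed by $\iota$ come in pairs with equal contributions. A point where $\xi$ crosses the fixed locus contributes $\nu$ times the square of its coefficient. The arcs of the fixed locus are the axes of the reflections in $\cD_j$, taken up to $\Gamma_0(M)$-conjugacy. Hence
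\begin{equation}\label{eq:wu}
B(x,T_jx)\equiv\sum_{g}\nu(g)\Bigl(\int_{\mathrm{axis}(g)}x\Bigr)^2 ,
\end{equation}
where $g$ runs through the conjugacy classes of elements of trace zero in $\cD_j/\pm1$. Such an element satisfies $a^2\equiv j\bmod N_1$. This proves (2).

For $j=1$, the axis joins two cusps. Both denominators are divisible by $P$, and for each $q$ exactly one of them is divisible by $q$. So the endpoint whose denominator is divisible by $q_0$ is carried to the cusp $\infty$ by a unique product of the $w_q$ with $q\ne q_0$. The reflections that fix $\infty$ are $\mat{-1}{b/P}01$, with $b$ taken modulo $2P$, and the axis runs from $b/2P$ to $\infty$. By the definition of $T_2$,
\[ \sum_{b\bmod2P}\chi(b)\int_{b/2P}^\infty x=\chi(2)\,e((T_2-1)x). \]
Squaring is additive modulo $\varpi$, so \eqref{eq:wu} gives (1).
\end{proof}

\subsection{The $L$-value as a local pairing}
Let $S$ be the set of primes dividing $2M$, and let ${}^*$ denote the $\Lambda_n$-dual.

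\begin{lemma}\label{lem:rec}
There are a class $\frd\in H^1(G_2,H_n^*)$ coming from a point of the formal group, and an element $\eta\in\T_n$ with $\eta\doteq(1+T_2)^2$ modulo $\varpi$, such that
\[ \langle z(x),\frd\rangle=e\Bigl(\eta\prod_q(q-U_q)\,x\Bigr)\qquad\text{for all }x\in H_n . \]
\end{lemma}
\begin{proof}
Let $\zeta=\exp(2\pi i/P)$. Let $y_a$ be the point of the residue disc of $\infty$ with Tate parameter $2\zeta^a$, and let $\frd$ be the Kummer class of $\sum_a\chi(a)(y_a-\infty)$. For a cusp form $\omega$, let $b_j(\omega)=a_j(\omega)\sum_a\chi(a)\zeta^{aj}$ be the Fourier coefficients of $\sum_a\chi(a)\omega(\,\cdot+a/P)$. For $\omega=\exp^*z(x)$, the logarithm of the formal group gives
\[ \langle z(x),\frd\rangle=\sum_{j\ge1}b_j(\omega)\frac{2^j}{j}=b_1(\eta_0\,\omega)\qquad\text{with }\eta_0\in2(1+T_2)+4\T_n . \]

On the other hand, $-e(\omega)$ is the value at $s=1$ of $\sum_jb_j(\omega)j^{-s}$. This is $b_1(\omega)$, multiplied by $L_S(1)$ and by the local factors at $S$. The factors at $2$ and $q$ are $2/(3-T_2)$ and $q/(q-U_q)$. At $\ell\mid P_0$ the factor is $1$. At $\ell\mid Q$ it is the unit $1-N_\ell U'_\ell/(\ell-U'_\ell)$ of $\T_n$. Here $N_\ell=\sum_{a\in(\Z/\ell)^\times}[a]\in\frm$, and $U'_\ell$ is $U_\ell$ normalized by the part of $\chi$ prime to $\ell$.

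By (K1), $e(\omega)=e(L_S(1)x)$. Cancelling $L_S(1)$ gives the formula, with $\eta\doteq\frac12\eta_0(3-T_2)$. On the components where $L_S(1)=0$, both sides vanish.
\end{proof}

The pairing $B$ gives $\cM_n^*\cong\cM_n$ by the Krull--Schmidt theorem, and hence $H_n^*\cong H_n(1)$. Under this isomorphism $\frd$ is orthogonal to $\T_n\frd$, since $H^1_f$ is isotropic. This relation, Proposition~\ref{prop:wu} and Lemma~\ref{lem:rec} all pass to the limit.

\section{Dealing with $p=2$}\label{s:two}

We prove Theorem~\ref{thm:B}. By Proposition~\ref{prop:u}, we must show that $u$ is a unit.

\subsection{Set-up}
Take $N_1$ and $\cX$ as in Proposition~\ref{prop:comp}, and suppose that $u$ is not a unit. Then $u$ vanishes at some point $\frp$ of codimension one in $\cX$. Let $D$ be a complete discrete valuation ring that dominates the local ring of $\cX$ at $\frp$. Let $K$ be its fraction field and $\ord$ its valuation, and put $V=\rho\otimes D$. We will show that $\ord u\le0$, which is a contradiction.

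By Lemma~\ref{lem:codim}, modulo $\frp$ we have $\rho(c)\ne1$ and $\rho|_{G_q}\ne1$, and $\rho$ is ramified at $2$ if $a_2=1$. Moreover, at most one of $1+a_2$ and the $t_q$ is a non-unit in $D$.

Let $v$ be a place as in \eqref{eq:local}. Some $\rho(g')-\alpha_v(g')$ is non-zero modulo $\frp$, and it has determinant zero. Its image is a $G_v$-stable direct summand $\rho_v^+$ of $\rho\otimes\T_\frp$, with quotient character $\alpha_v$. We define $s_q,t_q\in\T_\frp$ using this line. Then $t_q(U_q^2-1)=0$.

By Lemma~\ref{lem:mult1}, $H_\frp$ has a basis $x_0,cx_0$ with $x_0\in H$. For $y\in\T$ we have $B(yx_0,cx_0)=-B(yx_0,cx_0)$, so this value is zero. Hence $\tau(y)=B(yx_0,x_0)$ generates $\Hom_\Lambda(\T,\Lambda)_\frp$. Define $\mathbf e\in\T_\frp$ by the condition that the functional $y\mapsto e(yx_0)$ equals $\mathbf e\tau$.

Let $\psi_q\colon\Gamma\to\F_2$ be the quadratic character of conductor $q$. Let $G$ be the quotient of $\Gamma$ cut out by the $\psi_q$, with dual basis $(g_q)$. Define a matrix $\cR$ over $K$ by
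\[ \cR_{qq'}=\psi_{q'}(\varphi_q)\quad(q\ne q'),\qquad\cR_{qq}=\psi_q(\varphi_q)+s_q/t_q . \]
By Lemma~\ref{lem:codim}, $\det\cR\ne0$.

\subsection{The tangent space}
For $W=K$ or $W=K/D$, let $\Sel(W)\subset H^1(\Gamma,V'\otimes W)$ consist of the classes that lie in $W\vartheta$ at $2$ and come from $V_q'^+\otimes W$ at each $q$. By Proposition~\ref{prop:comp}, $\Sel(K)=K\vartheta$. Put
\[ \mu=\len_D\bigl(\Sel(K/D)\big/(K/D)\vartheta\bigr),\qquad\delta=(1+a_2)\prod_qt_q . \]

\begin{lemma}\label{lem:tan}
Consider the $\Lambda$-derivations $\T\to W$ that kill all $U_q$. For $W=K$ they are zero. For $W=K/D$ they form a module of length at most
\[ \mu+\ord\Bigl((1+a_2)^2\det\cR\prod_qt_q\Bigr). \]
\end{lemma}
\begin{proof}
A derivation gives a deformation of $V$, hence a class in $H^1(\Gamma,\ad^0V\otimes W)$. We claim that its image in $H^1(\Gamma,V'\otimes W)$ lies in $\Sel(W)$. At $q$ this holds because the line $\rho_q^+$ deforms. At $2$ the cocycle lifts to $\ad^0V\otimes K$, by the smoothness of $R_2$ or by the freeness of the flat cocycles. So Lemmas~\ref{lem:theta}(1) and~\ref{lem:at2}(2) apply.

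By Lemma~\ref{lem:theta}(1), it remains to bound the derivations whose deformation is $V\otimes(1+\eps\psi)$ for some $\psi\colon\Gamma\to W$. The character $\psi$ is unramified at the primes dividing $P$. Indeed, the two local characters there are residually distinct, and their restrictions to inertia are fixed by $\Lambda$.

At a place where $V=\mat{\alpha^{-1}}\xi0\alpha$, let $e_1+\eps xe_2$ span the deformed line, with $x\in W$. Its invariance means that $(\alpha^2-1)x=0$. The character on it is multiplied by $1+\eps(\psi+x\alpha\xi)$.

At $2$ in the ordinary case, this gives $\psi=x\xi$ on $I_2$, with $(1+a_2)^2x=0$. In the non-ordinary case $\psi|_{I_2}=0$ by Lemma~\ref{lem:at2}(1). So $\psi|_{I_2}$ lies in a module of length at most $2\ord(1+a_2)$, and it is zero when $W=K$. At $q$ we get $\psi=x\xi$ on $G_q$, hence
\[ t_q\psi(\varphi_q)+s_q\psi(\sigma_q)=0 . \]
For $\psi=\sum w_{q'}\psi_{q'}$ this is a linear system with determinant $\det\cR\prod_qt_q$.

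Finally, $\psi=0$ forces $x=0$ at $2$, because $1+a_2$ and $\xi|_{I_2}$ do not both vanish at $\frp$. The derivation then kills the traces, $T_2$ and all the operators $U$. These generate $\T$, so the derivation is zero.
\end{proof}

The same computation shows that the twist by $\sum w_{q'}\psi_{q'}$, with $w_{q'}\in K$, changes $U_q$ by $\sum_{q'}\cR_{qq'}w_{q'}$.

\subsection{An upper bound for the $L$-value}
Let $\T_K$ be the localization of $\T\otimes_\Lambda K$ at its natural $K$-point, and let $\frn$ be its maximal ideal.

\begin{proposition}\label{prop:upper}
We have $\T_K\cong K[G]$, and $\rho\otimes\T_K$ is the twist of $V\otimes K$ by the tautological character of $G$. Moreover,
\[ \mathbf e\equiv e'\sum_q(U_q-1)\pmod{\frn^2} \]
for some $e'\in K^\times$ with $2\ord((1+a_2)e')\le\mu+2\ord\delta$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:tan}, the ideal $\frn$ is generated by the $U_q-1$. These have square zero, so $1+\frn$ is an $\F_2$-vector space.

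We show by induction on $i$ that $\rho\equiv V\otimes\psi\bmod\frn^i$ for a character $\psi\colon G\to1+\frn$. The difference of the two representations modulo $\frn^{i+1}$ is a cocycle with the local properties used in Lemma~\ref{lem:tan}, except that $U_q$ may vary. It is therefore a twist that is unramified outside $N_1$, and we absorb it into $\psi$. We obtain a surjection $K[G]\to\T_K$ with
\[ U_q-1\equiv\sum_{q'}\cR_{qq'}(g_{q'}-1)\pmod{\frn^2}. \]

Both sides of the congruences in Proposition~\ref{prop:wu} are additive and Frobenius-linear in $x$, so they remain valid after extending scalars to $K$. As the $t_q$ are units in $\T_K$, they apply to all $x\in\T_Kx_0$. Every element of $G$ has a lift to $\Gamma$ whose trace on $\rb$ is non-zero. So part (2) and the Chebotar\"ev theorem give $\tau(g)=0$ for $1\ne g\in G$.

Hence $\tau$ is $\kappa$ times the coefficient of the identity, for some $\kappa\in K^\times$. This functional kills no non-zero ideal of $K[G]$, so $\T_K=K[G]$. Put $N_G=\sum_{g\in G}g$. Then
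\[ \prod_q(1+U_q)=\det\cR\cdot N_G . \]
For $y\in K[G]$ with augmentation $\bar y$ we have $\tau(y^2)=\kappa\bar y^2$. So part (1) says that
\[ \chi(2)(1+T_2)\prod_{q\ne q_0}(1+U_q)\cdot\mathbf e=\kappa^{-1/2}N_G\qquad\text{for every }q_0 . \]
It follows that $\mathbf e$ has the stated form, with
\begin{equation}\label{eq:kappa}
\bigl(\chi(2)(1+a_2)\,e'\det\cR\bigr)^2=\kappa^{-1}.
\end{equation}

It remains to bound $\kappa^{-1}$. We use the inequality between tangent space and congruence ideal from \cite{Wil}. Let $\T_D$ be the local factor of $\T\otimes_\Lambda D$ through which the map to $D$ factors, and let $I$ be the kernel of that map. A Fitting ideal is contained in the annihilator. So there is $j\in\T_D$ with $jI\subset(U_q-1:q\mid N_1)$, whose image $\bar\jmath\in D$ has valuation equal to the length estimated in Lemma~\ref{lem:tan}.

Since $t_q(U_q^2-1)=0$, the element $y=j\prod_qt_q(1+U_q)$ annihilates $I$. It therefore lies in the factor $\T_K$, where it equals $\bar\jmath\det\cR\prod_qt_q\cdot N_G$. As $\tau(y)\in D$, we obtain
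\[ \ord\kappa^{-1}\le\ord\Bigl(\bar\jmath\det\cR\prod_qt_q\Bigr)\le\mu+2\ord(\delta\det\cR). \]
Now use \eqref{eq:kappa}.
\end{proof}

\subsection{A lower bound for the $L$-value}

\begin{proposition}\label{prop:lower}
We have $2\ord((1+a_2)e')\ge2\ord u+\mu+2\ord\delta$.
\end{proposition}
\begin{proof}
\emph{Step 1: a direction.} We choose a character $\psi\colon G\to\F_2$ with two properties. First, $\psi|_{G_q}=0$ if $t_q$ is a non-unit. Second, $\varsigma=\sum_{q,q'}\cR_{qq'}\psi(g_{q'})$ is a unit of $D$.

To do so, take two primes $q_1,q_2\mid N_1$ at which $t_q$ is a unit. If $t_q$ is a non-unit for a third prime $q$, then one of $\psi_{q_1},\psi_{q_2},\psi_{q_1}+\psi_{q_2}$ vanishes on $G_q$. Its $\varsigma$ is a unit, since otherwise two independent conditions of Lemma~\ref{lem:codim} would hold at $\frp$. If all $t_q$ are units, then one of $\psi_{q_1},\psi_{q_2}$ works for the same reason.

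Let $\eps^2=0$. The character $1+\eps\psi$ defines a map $\T_\frp\to K[G]\to K[\eps]$. It takes values in $D[\eps]$, as one checks on the traces, on $T_2$ and on the operators $U$. It sends $\mathbf e$ to $\eps\varsigma e'$, and it sends $U_q$ to $1$ if $t_q$ is a non-unit.

\emph{Step 2: the Euler factors.} Let $R$ be the image of $\T_\frp$ in the localization of $\T$ at the generic point of $\cX$. This ring is $\cO$-flat and satisfies $U_q^2=1$, so $q-U_q$ is not a zero divisor. The map of Step~1 factors through $R$. Using $x_0$ and $\tau$, we regard $\frd$ as a class in $H^1(G_2,\rho\otimes R)$. It satisfies $\frd\cup\frd=0$.

By \eqref{eq:PT}, $H^2(C\otimes R)$ surjects onto the sum of the free module $\rho_B/(1-c)$ of rank one and the modules $H^2(G_q,\rho/\rho_q^+)=R/(q-U_q)$. Let $C_1$ be the fiber of this map. It is a complex $R^{m+1}\to R^m$. If $\beta_1$ is its vector of maximal minors, then $\beta(x_0)\doteq\prod_q(q-U_q)\beta_1$. So Proposition~\ref{prop:u} and Lemma~\ref{lem:rec} give
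\begin{equation}\label{eq:rec}
u\,\langle\beta_1,\frd\rangle\doteq\eta\,\mathbf e .
\end{equation}

We have $H^2(G_q,\rho)=\rho(-1)_{G_q}$, and the kernel of its map to $R/(q-U_q)$ is $R/(U_q-1,t_q)$. So $H^2(C_1)$ surjects onto $H^2(G_2,\rho)\oplus\bigoplus_qR/(U_q-1,t_q)$. Over $D[\eps]$ this module surjects onto $D[\eps]/\tilde\delta$, where $\tilde\delta$ is the image of $(1+T_2)\prod_qt_q$. Let $C_2$ be the fiber of the resulting map from $C_1\otimes D[\eps]$. Its vector of minors $\beta_2$ satisfies $\beta_1\doteq\tilde\delta\beta_2$.

\emph{Step 3: the local class.} Over $D[\eps]$ we have $\frd=(1+T_2)\frd_1$ modulo $D$-torsion, for some integral class $\frd_1$. This needs proof only when $a_2=1$ at $\frp$. In that case $\frd$ is given by a flat cocycle in $\rho_2^+$. Modulo $1+T_2$, the flat cocycles are the homomorphisms on $\Gal(\Q_2(\sqrt{-1},\sqrt5)/\Q_2)$. Since $\rho$ is ramified at $2$ modulo $\frp$, they are spanned by the unramified ones and by the extension cocycle $\xi$. The former lift to torsion classes, and $\xi$ is a coboundary in $\rho/(1+T_2)$. This proves the claim.

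Let $\mathbf A(\eps)$ be the square matrix obtained by adjoining to the differential of $C_2$ a row that represents $\langle\,\cdot\,,\frd_1\rangle$. Then $\det\mathbf A(\eps)\doteq\langle\beta_2,\frd_1\rangle$. So \eqref{eq:rec} becomes
\begin{equation}\label{eq:det}
u\,\tilde\delta\,\det\mathbf A(\eps)\doteq\eps\,(1+a_2)\,e' .
\end{equation}

\emph{Step 4: the kernel.} Let $\mathbf A'$ be obtained from $\mathbf A(0)$ by squaring all entries. Its kernel on $W$ is a subgroup of $H^1(\Gamma,V'\otimes W)$, cut out by three kinds of conditions. We check them on $\Sel(W)$.
\begin{itemize}
\item The conditions that define $C_1$ factor through $H^1(G_q,(V'/V_q'^+)\otimes W)$, where our classes vanish.
\item The condition that defines $C_2$ is local and takes values in a module of finite length. Our classes lie locally in divisible groups, namely $W\vartheta$ and the image of $\Hom(G_q,W)$. So it holds as well.
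\item The last row kills $\vartheta$, because $\vartheta\cup\mathrm{Fr}(\frd_1)=\frd_1\cup\frd_1=0$ by Lemma~\ref{lem:theta}(2).
\end{itemize}

In particular, $\vartheta$ is a non-zero kernel vector, so $\det\mathbf A(0)=0$. Therefore $\det\mathbf A(\eps)$ is $\eps$ times a $D$-linear combination of the submaximal minors of $\mathbf A(0)$. By \eqref{eq:det} these minors are not all zero. Let $\mu_0$ be their least valuation. The kernel of $\mathbf A'$ on $K/D$ is then an extension of a module of length $2\mu_0$ by $(K/D)\vartheta$. So $2\mu_0\ge\mu$, and taking valuations in \eqref{eq:det} gives the result.
\end{proof}

Propositions~\ref{prop:upper} and~\ref{prop:lower} give $\ord u\le0$. This contradiction proves Theorem~\ref{thm:B}.\qed

\section{Odd primes}\label{s:odd}

We collect the known cases of the Main Conjecture that we need.

\subsection{Results from Main Conjectures}

\begin{proposition}\label{prop:odd}
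Let $f\in S_2(\Gamma_0(N))$ be a newform with $L(f,1)\ne0$. Let $\lambda\mid p>2$, and assume that $\rb=\rb_\lambda$ is irreducible. Then $\BSD(f,\lambda)$ holds in each of the following cases.
\begin{enumerate}
\item We have $a_p\notin\lambda$, and the $\mathscr L$-invariant is non-zero if $p\mid N$ and $a_p=1$. Moreover, either $\rb$ is ramified at a prime $q\ne p$ with $q\parallel N$, or $p\ge7$ and the image of $\rb$ contains $\SL_2(\F_p)$.
\item The reduction at $p$ is potentially good, and the semisimplification of $\rb|_{G_p}$ is not of the form $\eta\oplus\eta$ or $\eta\oplus\eta\cyc$. Moreover, $\rb$ is ramified at a prime $q\parallel N$ with $a_q=-1$.
\item The level $N$ is squarefree and $a_p\in\lambda$.
\end{enumerate}
\end{proposition}
\begin{proof}
Kato's Main Conjecture holds in case (2) by \cite[Theorem~1.7]{FW} and in case (3) by \cite[Theorem~A]{CLW}. Now apply Lemma~\ref{lem:descent}.

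In case (1) with a ramified prime $q$, the formula is \cite[Theorem~B]{Ski}, stated there for the canonical period of $f$. This period agrees with $\Omega$ up to a $\lambda$-adic unit. Indeed, a map $J_0(N)\otimes\cO_F\to A$ that is surjective on $\lambda$-adic homology is surjective at $\lambda$ on N\'eron Lie algebras, since $p$ is odd and semistable \cite[\S7.5, Theorem~4]{BLR}. Also, $f$ is a primitive N\'eron differential on $J_0(N)$ by the $q$-expansion principle.

Under the other hypothesis of (1), the image of every lift of $\rb$ contains a conjugate of $\SL_2(\Z_p)$ \cite{Man}. So some element of $G_{\Q(\mu_{p^\infty})}$ has coinvariants that are free of rank one. For $p\ge5$, \cite[Theorem~A]{Xu} proves the integral Main Conjecture for all residually irreducible ordinary newforms of even weight, trivial nebentypus and level prime to $p$ that have such an element. In \cite{Ski}, the prime $q$ serves only to provide the Main Conjecture for forms of this kind in the Hida family of $f$. The Fitting ideal argument and the descent given there then yield the formula for $f$.
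\end{proof}

\subsection{The semistable case}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
For $\lambda\mid2$ use Theorem~\ref{thm:B}. For odd $\lambda$ use (1) or (3) above. If $\rb_\lambda$ is unramified outside $p$, then by Serre's Conjecture \cite{KW1} it is not finite at $p$, and $p\ge11$. In that case $p\parallel N$ and $p$ divides the order of the image. So the image contains $\SL_2(\F_p)$ by Dickson's classification.
\end{proof}

\section{Examples}\label{s:ex}

We construct newforms to which the preceding results apply at every prime, and so prove Theorem~\ref{thm:A}.

\subsection{The level}
Fix a prime $m\equiv1\bmod2g$. Choose distinct primes $\ell_1,\dots,\ell_5>2m+1$ that are $1$ modulo $m$ and are congruent to $1,1,1,5,7$ modulo $8$, respectively. Let $P_0$ be their product. Let $\chi_0=\prod\chi_i$, where $\chi_i$ is a character of order $m$ modulo $\ell_i$. In this section $\chi$ denotes the odd character $\chi_0\cdot\bigl(\frac{\cdot}{\ell_5}\bigr)$.

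We will use odd primes $q_1,q_2,q_3$ such that $q_j$ is a non-residue modulo $\ell_i$ exactly when $i=j$. Choose $q_1$ and $q_2$ now, with $\chi_1(q_1)\ne1$ and $\chi_i(q_1)=1$ for $i>1$.

Say that a newform \emph{has type $\chi$} if its level is $P_0^2$ times a squarefree multiple of $q_1q_2$ prime to $P_0$, if $a_{q_1}=-1$, and if at each $\ell_i$ it is a principal series with inertial characters $\chi^{\pm1}$. For such a form and $p\mid P_0$, the representation $\rb|_{G_p}$ is either irreducible or has the characters $\cyc\chi^{\pm1}$ and $\chi^{\mp1}$ on inertia \cite[Theorem~6.11]{Sav}. On $I_p$ the character $\chi^2$ has order $m<(p-1)/2$. So the condition at $p$ in Proposition~\ref{prop:odd}(2) holds.

Call a semisimple representation in odd characteristic $p$ \emph{bad} if it arises from a form of type $\chi$, is unramified outside $pP_0$, and is finite at $p$ unless $p\mid q_1q_2P_0$. Every reducible reduction of a form of type $\chi$ in odd characteristic is bad.

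\begin{lemma}
There are only finitely many bad representations. If $\sigma=\sigma_{\ell_3}^m$, then $-1$ is not an eigenvalue of $\sigma$ on any of them.
\end{lemma}
\begin{proof}
For each $p$ there are finitely many, by Serre's Conjecture and class field theory. Let $p\nmid q_1q_2P_0$. Then a bad representation comes from one of finitely many eigenforms of weight $2$ and level dividing $P_0^2$, and $p$ divides the norm of $a_{q_1}+q_1+1$. For a cusp form this number is non-zero by the Weil bound. For an Eisenstein series it equals $(1+\psi(q_1)^{-1})(1+q_1\psi(q_1))$, where $\psi$ is a product of local components of $\chi$ and their inverses. This is non-zero because $\psi(q_1)$ has odd order. So only finitely many $p$ occur.

If $p\ne\ell_3$, then $\sigma$ acts trivially. If $p=\ell_3$, then $\cyc(\sigma)$ has order $(p-1)/m>2$ modulo $p$. The eigenvalues are either $1$ and $\cyc(\sigma)$, or they are conjugate over $\F_p$ with product $\cyc(\sigma)$. In neither case is one of them $-1$.
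\end{proof}

Let $L$ be the compositum of the fields cut out by the bad representations and of the quadratic fields of conductor $\ell_i$. Fix an imaginary quadratic field $K\not\subset L$ in which $q_1$, $q_2$ and the $\ell_i$ are inert. Let $q_3$ be any sufficiently large prime that is inert in $K$ and has Frobenius $\sigma$ in $L$. It has the required residue symbols.

\subsection{Non-vanishing}
The next argument is an instance of the stability of averages of toric periods; see \cite{MiR}.

\begin{lemma}\label{lem:exist}
There is a newform $f$ of type $\chi$ and level $q_1q_2q_3P_0^2$ with $a_{q_j}=-1$ for all $j$ and $L(f,1)\ne0$.
\end{lemma}
\begin{proof}
Let $\mathfrak B$ be the definite quaternion algebra of discriminant $q_1q_2q_3$, and fix a maximal order containing $\cO_K$. Let $U\subset\hat{\mathfrak B}^\times$ be generated by the center and the following local groups: $\mathfrak B_{q_j}^\times$ at $q_j$, an Iwahori subgroup of the units of the order at $\ell_i$, and the units of the order elsewhere. Let $\eta$ be the character of $U$ that is trivial on the center, is $(-1)^{\ord\operatorname{Nrd}}$ at $q_j$, and is the local component of $\chi(a/d)$ at $\ell_i$.

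We claim that $\eta(x)=1$ whenever $btx=t'$ with $b\in\mathfrak B^\times$, $t,t'\in\hat K^\times$ and $x\in U$. In this situation a maximal order contains both $\cO_K$ and $b\cO_Kb^{-1}$. If these did not commute, they would generate an order whose discriminant is bounded in terms of $K$ and divisible by $q_3$. So $b$ normalizes $K$.

If $b\in K^\times$, then $\eta(x)=1$ because the $q_j$ and the $\ell_i$ are inert. Otherwise $x$ has trace zero, and its norm has odd valuation at each $q_j$. Then $\eta(x)=(-1)^3\chi(-1)=1$. This proves the claim.

Hence $btx\mapsto\eta(x)$, extended by zero, is an automorphic form on $\mathfrak B^\times$ with non-zero period over $K$. No one-dimensional representation contains $\eta$. So some infinite-dimensional automorphic representation contains $\eta$ and has a non-zero toric period. Its Jacquet--Langlands transfer $f$ has the required local components, and $L(f/K,1)\ne0$ by Waldspurger's theorem \cite{Wal}.
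\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}
Let $f$ be as in Lemma~\ref{lem:exist}. It is a quadratic twist of an admissible form.

\emph{Odd primes.} Let $\lambda\mid p>2$. If $\rb_\lambda$ were bad, then $p\neq q_3$, and $\varphi_{q_3}$ would have the eigenvalue $-1$. This contradicts the choice of $q_3$. So $\rb_\lambda$ is irreducible. Moreover, it is either ramified at some $q_j\ne p$, or $p=q_3$ and it is not finite at $p$. In the second case its image contains $\SL_2(\F_p)$.

Proposition~\ref{prop:odd}(1) now applies if $p\nmid P_0$ and $a_p\notin\lambda$. Proposition~\ref{prop:odd}(2) applies in the remaining cases; at a good non-ordinary prime, $\rb_\lambda|_{G_p}$ is irreducible.

\emph{Primes above $2$.} Let $\lambda\mid2$. If $\rb_\lambda$ were reducible over $\bar\F_2$, its constituents would be $\psi^{\pm1}$ with $\psi=\prod\chi_i^{\pm1}$ and $\psi(q_1)=1$. This contradicts the choice of $q_1$.

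Suppose that $\rb_\lambda$ is induced from $\Q(\sqrt d)$. The image of $G_{\ell_i}$ is abelian and contains an element of order $m$, so each $\ell_i$ splits in $\Q(\sqrt d)$. Hence $d$ lies in the group generated by $-1,2,q_1,q_2,q_3$ modulo squares, and it is a square modulo every $\ell_i$. Our residue conditions force $d$ to be a square, a contradiction. So the image is non-solvable, and Theorem~\ref{thm:B} applies. Thus strong BSD holds for $A$.

\emph{Simplicity and dimension.} Suppose that $f^\sigma=f\otimes\psi$ for an embedding $\sigma$ of $F$ and a Dirichlet character $\psi$. Then $\psi^2=1$, and comparing levels shows that $\psi$ is unramified outside $P_0$. The $2$-primary part of each local component of $\chi$ is fixed by conjugation and by inversion. So $\psi$ is unramified at the $\ell_i$ as well, and hence trivial. Thus $f$ has neither complex multiplication nor inner twists, and $A$ is absolutely simple by \cite[Theorem~5.1]{Rib}.

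The traces of inertia at $\ell_1$ lie in $F$. So $F\supset\Q(\mu_m)^+$, and $g$ divides $\dim A$. Finally, $q_1,q_2,q_3$ are exactly the primes at which $A$ does not have potentially good reduction. The infinitely many choices of $q_3$ therefore give varieties that are pairwise non-isogenous over $\bar\Q$.\qed

\end{document}
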